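\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\curl}{\nabla\times}
\numberwithin{equation}{section}

\begin{document}

\title[The Brezis-Nirenberg problem for large parameters]{Solutions of the three-dimensional Brezis-Nirenberg problem for all large parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Brezis-Nirenberg problem
$$-\Delta u=\lambda u+|u|^{2^*-2}u,\qquad u\in H^1_0(\Omega),$$
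in an arbitrary bounded domain $\Omega\subset\R^N$, $N\geq3$. We prove that it has a nontrivial solution for every $\lambda\geq\Lambda_Nr^{-2}$, where $r$ is the inradius of $\Omega$, and that the number of solutions tends to infinity with $\lambda$. The main case is $N=3$. The same argument applies to critical Schr\"odinger equations with strong periodic potentials and to the critical curl-curl problem. It combines a local upper bound for high-dimensional linking levels with a count of Morse indices, and it does not require the level to lie below the compactness threshold.
\end{abstract}

\maketitle

\noindent{\bf MSC 2020:} Primary: 35B33; Secondary: 35J20, 35Q55, 35Q61, 58E05

\noindent{\bf Keywords:} Brezis-Nirenberg problem, critical exponent, strongly indefinite functional, linking, Nehari-Pankov manifold, Morse index, curl-curl problem.

\section*{Introduction}
\setcounter{section}{1}

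This paper deals with the equation
\begin{equation}\label{eq}
-\Delta u+V(x)u=\Gamma(x)|u|^{2^*-2}u,\qquad u\in H^1_0(\Omega),
\end{equation}
where $\Omega\subset\R^N$ is open, $N\geq3$, $2^*=\frac{2N}{N-2}$ and $-\Delta+V$ has spectrum below $0$. For $N=3$ its solutions are profiles of standing waves of the quintic Schr\"odinger equation, for instance in a cavity or in a periodic lattice. The model case is the problem of Brezis and Nirenberg \cite{BN},
\begin{equation}\label{B}
-\Delta u=\lambda u+|u|^{2^*-2}u,\qquad u\in H^1_0(\Omega),
\end{equation}
in a bounded domain. We write $\lambda_1\leq\lambda_2\leq\dots$ for the Dirichlet eigenvalues of $-\Delta$.

If $N\geq5$, then \eqref{B} has a nontrivial solution for every $\lambda>0$. For $N=4$ this is known when $\lambda$ is not an eigenvalue, or is an eigenvalue of low multiplicity \cite{BN,CFP,GR,CW}. In smooth domains there are infinitely many solutions if $N\geq7$ \cite{DS}. For $N=4,5,6$ the number of solutions guaranteed for all $\lambda$ in a general domain is of the order of $N$ \cite{CW,CSZ}.

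Much less is known for $N=3$. Positive solutions exist in a left neighbourhood of $\lambda_1$ \cite{BN,Druet}. Cerami, Fortunato and Struwe \cite{CFS} found solutions for $\lambda\in(\lambda_k-S|\Omega|^{-2/3},\lambda_k)$, where $S$ is the Sobolev constant. These intervals need not cover a half-line: in the cube $(0,\pi)^3$ their length is less than $0.56$, and the eigenvalues are integers. Cheikh Ali and Premoselli \cite{CP} recently described, by means of the Green function, the left neighbourhoods of eigenvalues in which least energy solutions exist. Results valid for all large $\lambda$ have relied on symmetry, as in the work of Comte \cite{Comte} and of Sun, Wei and Yang \cite{SWY} on the ball. To our knowledge it has remained open whether \eqref{B} is solvable for all large $\lambda$ in a general domain of $\R^3$.

The periodic problem has the same gap. When $0$ lies in a finite spectral gap, Chabrowski and Szulkin \cite{CS} solved \eqref{eq} for $N\geq4$, assuming that $\Gamma$ is flat at a maximum point where $V<0$ (see also \cite{SWW}). Their theorem leaves out $N=3$.

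We answer the question about \eqref{B} by proving a criterion for \eqref{eq} which involves $V$ on a single cube. In Section \ref{sect:Var} we assume:
\begin{itemize}
\item[($\Gamma$)] $\Gamma$ is measurable and $1\leq\Gamma\leq\kappa$ for some constant $\kappa$.
\item[(V1)] $V\in L^\infty(\Omega)$ and one of the following holds:\\
(a) $\Omega$ has finite measure;\\
(b) $\Omega=\R^N$, $V$ and $\Gamma$ are $\Z^N$-periodic and $0\notin\sigma(-\Delta+V)$.
\item[(V2)] There are $\ell,R>0$ and an open cube $D\subset\Omega$ with side $2\pi\ell$ such that
$$|\ell^2V(x)+R^2|\leq R\quad\hbox{for a.e. }x\in D.$$
\end{itemize}
Thus $V$ is nearly a negative constant on a cube which is $R$ wavelengths wide. In case (a), $0$ may be an eigenvalue of any multiplicity.

Solutions of \eqref{eq} are the critical points of
$$\J(u)=\frac12Q(u)-\frac1{2^*}\int\Gamma|u|^{2^*}\,dx,\qquad Q(u)=\int|\nabla u|^2+Vu^2\,dx.$$
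Let $X^+$ and $\tX$ be the spectral subspaces of $-\Delta+V$ in $H^1_0(\Omega)$ corresponding to $(0,\infty)$ and $(-\infty,0]$. The usual candidate for a critical value is the infimum of $\J$ on the Nehari-Pankov manifold $\cN$, which consists of those $u\notin\tX$ for which $\J'(u)$ vanishes on $\R u\oplus\tX$ (see \cite{Pankov,SWW,Mederski}, and \cite{GW} for a recent use). One has
\begin{equation}\label{NP}
\inf_{\cN}\J=\inf_{u\in X^+\setminus\{0\}}\ \sup_{\R u\oplus\tX}\J .
\end{equation}
For $\Gamma=1$ this level is known to be critical if it lies below $\frac1NS^{N/2}$. In dimension three that inequality depends on $\Omega$ and $V$ globally, and we shall not use it.

The main result reads as follows.

\begin{Th}\label{Th1}
For each $N\geq3$ there are constants $\Lambda_N$ and $E_N$ with the following property. Let $\Omega\subset\R^N$ be an open set of finite measure which contains a ball of radius $r$. Then for every $\lambda\geq\Lambda_Nr^{-2}$ problem \eqref{B} has a solution $u$ with $0<\J(u)\leq E_N$. Moreover, the number of solutions of \eqref{B} tends to infinity as $\lambda\to\infty$.
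\end{Th}

Together with \cite{CFP,GR} this shows that for $N=4$ at most finitely many $\lambda>0$ are exceptional. The existence statement is a special case of the next theorem.

\begin{Th}\label{Th2}
There is $R_0=R_0(N,\kappa)$ such that \eqref{eq} has a nontrivial solution whenever ($\Gamma$), (V1) and (V2) hold with $R\geq R_0$.
\end{Th}

In particular, let $V_0$ be continuous, periodic and negative somewhere, and let $\Gamma$ be periodic and satisfy ($\Gamma$). Then \eqref{eq} with $V=\lambda V_0$ has a nontrivial solution in $H^1(\R^N)$ for every large $\lambda$ with $0\notin\sigma(-\Delta+\lambda V_0)$. This includes $N=3$, and no flatness of $\Gamma$ is needed.

Our last result concerns time-harmonic electric fields in a cavity with a perfectly conducting boundary:
\begin{equation}\label{curl}
\curl(\curl u)=\lambda u+|u|^4u\ \hbox{ in }\Omega,\qquad \nu\times u=0\ \hbox{ on }\partial\Omega,
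\end{equation}
where $\nu$ is the outer normal. Mederski and Szulkin \cite{MS} obtained solutions for $\lambda$ in one-sided neighbourhoods of the eigenvalues, and raised the question of the remaining $\lambda$.

\begin{Th}\label{Th3}
Let $\Omega\subset\R^3$ be a bounded domain which is convex or of class $C^{1,1}$. Then \eqref{curl} has a nontrivial weak solution for every sufficiently large $\lambda$.
\end{Th}

We point out what is not proved. The solutions are not claimed to be ground states. The constant $\Lambda_3$ is computable but very large, and we do not decide whether \eqref{B} is solvable in dimension three for every $\lambda\in[\lambda_1,\Lambda_3r^{-2})$.

Our upper bound for the linking level is in the spirit of the approach of Mederski \cite{Mederski} to subcritical periodic systems. There a linking level is bounded by the supremum of $\J$ over a half-space built on the whole of $\tX$, with no reduction to $X^+$ and no unique maximum point. The supremum is estimated by a pointwise inequality in which the component from $\tX$ disappears, and the solution is a weak limit. We estimate a similar supremum, but replace the line $\R u$ in \eqref{NP} by a space $Y$ of functions supported in $D$. We construct $Y$ with
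$$\dim Y\geq cR^{N-1},\qquad \sup_{Y\oplus\tX}\J\leq CR^{N/2},$$
regardless of what $\tX$ is. This gives approximate solutions with energy $O(R^{N/2})$ and at least $cR^{N-1}$ nonpositive directions of $\J''$ in $X^+$. By the Cwikel-Lieb-Rozenblum inequality, the concentrating part of a sequence can create only a number of such directions proportional to its energy. Since $N-1>N/2$, the weak limit cannot vanish.

Combining Morse indices with semiclassical eigenvalue bounds is an idea of Bahri and Lions \cite{BL} and Tanaka \cite{Tanaka}, who used it for subcritical problems with perturbed symmetry. Testing with a window of frequencies above $\lambda$ goes back to \cite{CFS}. Compactly supported test functions satisfying a fourth order inequality are familiar from the theory of transmission eigenvalues \cite{PS}.

Section \ref{sect:CPT} contains the linking theorem. Theorems \ref{Th1} and \ref{Th2} are proved in Section \ref{sect:Var}. The curl-curl problem needs different function spaces and is treated separately in Section \ref{sect:Curl}.

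\section{Critical point theory - Morse indices via linking}\label{sect:CPT}

Let $X=X^+\oplus\tX$ be a finite-dimensional Euclidean space. Suppose that $\J\in C^2(X,\R)$ satisfies:
\begin{itemize}
\item[(A1)] $\J$ is even.
\item[(A2)] $\J(u)\to-\infty$ as $\|u\|\to\infty$, and $\J'(u)(u)<0$ whenever $\|u\|$ is large.
\end{itemize}
The following is a version of the index estimates in \cite{BL,Tanaka}. We give a proof in the form needed here.

\begin{Th}\label{ThAbs}
Assume (A1) and (A2), and let $Y\neq\{0\}$ be a subspace with $Y\cap\tX=\{0\}$. Then there are a critical point $u$ of $\J$ and a subspace $Z\subset X^+$ such that
$$\J(u)\leq c:=\sup_{Y\oplus\tX}\J,\qquad \dim Z=\dim Y,\qquad \J''(u)[w,w]\leq0\ \hbox{ for }w\in Z.$$
\end{Th}

\begin{proof}
Let $d=\dim X^+-\dim Y$ be the codimension of $Y\oplus\tX$. Fix a closed ball $B$ centred at $0$ such that $\J<c$ and $\J'(u)(u)<0$ on $\partial B$. Suppose that the conclusion fails.

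{\em Step 1. There is $\delta>0$ such that $\J''(u)$ has at least $d+1$ eigenvalues greater than $\delta$ whenever $u\in B$, $\J(u)\leq c+\delta$ and $\|\J'(u)\|\leq\delta$.}

Otherwise compactness gives a critical point $u$ with $\J(u)\leq c$ at which $\J''(u)$ has at most $d$ positive eigenvalues. Then $\J''(u)\leq0$ on a subspace of codimension at most $d$. Its intersection with $X^+$ has dimension at least $\dim Y$, contrary to our supposition.

{\em Step 2. There is a symmetric set $U\subset B$, disjoint from $Y\oplus\tX$, such that $B$ has the homotopy type of $U$ with cells of dimension at least $d+1$ attached.}

By mollification we find a smooth even function $G$ with $\|G-\J\|_{C^2(B)}<\delta/4$, such that $G<c$ and $G'(u)(u)<0$ on $\partial B$. Choose a regular value $b\in(c+\delta/4,c+\delta/2)$ of $G$ and put $U=\{u\in B:G(u)\geq b\}$. This set is symmetric and misses $Y\oplus\tX$ and $\partial B$.

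The critical points of $G$ in $B\setminus U$ form a compact subset of $\mathrm{int}\,B\setminus U$. A small perturbation supported near this subset gives a function $G_1$, not necessarily even, such that $\|G_1-\J\|_{C^2(B)}<\delta/2$, $G_1<b$ on $B\setminus U$, and all critical points of $G_1$ in $B\setminus U$ are nondegenerate. By Step 1 each of them has Morse index at least $d+1$ as a critical point of $-G_1$. The gradient flow of $G_1$ leaves $B$ positively invariant. The claim now follows from Morse theory \cite[\S3]{Milnor} applied to $-G_1$.

{\em Step 3. Conclusion.}

Since $B$ is contractible, Step 2 shows that $U\neq\emptyset$ and that every continuous map $S^i\to U$ with $0\leq i<d$ extends over the ball. There is an odd map $S^0\to U$. An odd map $S^i\to U$ with $i<d$ extends to the upper hemisphere of $S^{i+1}$, and then by oddness to $S^{i+1}$. Hence there is a continuous odd map $S^d\to U$. Its composition with the orthogonal projection onto $(Y\oplus\tX)^\perp\cong\R^d$ has no zero. This contradicts the Borsuk-Ulam theorem.
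\end{proof}

\section{Variational setting}\label{sect:Var}

Put $p=2^*$, $L=-\Delta+V$ and $A=\max\{1,\|V\|_\infty\}$. In case (a) of (V1) we work in $X=H^1_0(\Omega)$. In case (b) we use periodic approximations as in \cite{Pankov}, and work in $X=H^1(\mathbb T_n)$, where $\mathbb T_n=\R^N/n\Z^N$ and $n>2\pi\ell$ is an integer. Integrals are then taken over $\mathbb T_n$, and $D$ is regarded as a subset of $\mathbb T_n$. We write $\|\cdot\|$ for the $H^1$-norm and $|\cdot|_q$ for the $L^q$-norm.

In both cases $L$ has an $L^2$-orthonormal basis of eigenfunctions $e_i$, with eigenvalues $\mu_i\to\infty$. Let $\tX$ be the span of the $e_i$ with $\mu_i\leq0$, and let $X^+$ be the closed span of the others. Note that
\begin{equation}\label{norm}
\|w\|^2\leq Q(w)+2A|w|_2^2\quad\hbox{for }w\in X.
\end{equation}
The constants $c_1,C_1,C_2$ below depend only on $N$.

We begin with the upper bound for the linking level. The parameter $s$ is the width of the frequency window. Only the number of solutions will require $s$ to be large.

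\begin{Lem}\label{LemY}
Assume ($\Gamma$) and (V2), and let $4\sqrt N\leq s\leq R$. There is a subspace $Y\subset X$ of functions vanishing outside $D$ such that $Q$ is positive definite on $Y$,
$$c_1R^{N-1}s\leq\dim Y<\infty,\qquad\hbox{and}\qquad \J(\phi+v)\leq\frac{C_1}{N}(Rs)^{N/2}$$
for all $\phi\in Y$ and all $v\in X$ with $Q(v)\leq0$.
\end{Lem}

\begin{proof}
Choose coordinates so that $D=(0,2\pi\ell)^N$, and write $y=x/\ell$. Let $Y$ consist of the functions which vanish outside $D$ and are given on $D$ by
$$\phi=g(y)\prod_{i=1}^N(1-\cos y_i)^2,$$
where $g$ is a real trigonometric polynomial with frequencies $k\in\Z^N$, $R+s\leq|k|\leq R+2s$. These functions are of class $C^3$ and belong to $X$. The dimension of $Y$ is the number of such $k$. The unit cubes centred at these $k$ cover the shell $R+\frac54s\leq|\xi|\leq R+\frac74s$, so $\dim Y\geq c_1R^{N-1}s$.

The product shifts frequencies by at most $2\sqrt N\leq s/2$. Thus on $D$ each $\phi\in Y$ is a trigonometric polynomial in $y$ with frequencies $R+\frac s2\leq|k|\leq R+\frac52s$. For these frequencies
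$$Rs\leq|k|^2-R^2\leq\tfrac{45}4Rs.$$
On $D$ we have $\ell^2L=(-\Delta_y-R^2)+(\ell^2V+R^2)$, and the last term is bounded by $R\leq Rs/2$. Parseval's identity gives
$$Q(\phi)\geq\tfrac12Rs\,\ell^{-2}|\phi|_2^2,\qquad|L\phi|_2\leq12Rs\,\ell^{-2}|\phi|_2.$$
Hence $Q$ is positive definite on $Y$, and
\begin{equation}\label{tau}
|L\phi|_2^2\leq\tau Q(\phi),\qquad\hbox{where }\tau:=288Rs\,\ell^{-2}.
\end{equation}

Let $u=\phi+v$ with $Q(v)\leq0$. Denoting by $Q(\cdot,\cdot)$ the bilinear form, we get from \eqref{tau}
\begin{align*}
Q(u)&\leq Q(\phi)+2Q(\phi,u-\phi)=-Q(\phi)+2\int_D(L\phi)u\,dx\\
&\leq-Q(\phi)+\frac1\tau|L\phi|_2^2+\tau\int_Du^2\,dx\leq\tau\int_Du^2\,dx.
\end{align*}
Since $\frac\tau2t^2-\frac1p|t|^p\leq\frac1N\tau^{N/2}$ for all $t$, it follows that
$$\J(u)\leq\frac1N\tau^{N/2}|D|=\frac1N(2\pi)^N(288Rs)^{N/2}.\qedhere$$
\end{proof}

We recall the Cwikel-Lieb-Rozenblum inequality (see \cite{FLW}) in the following form.
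\begin{itemize}
\item[(CLR)] If $N\geq3$ and $0\leq W\in L^{N/2}(\R^N)$, then $\int Ww^2\,dx\leq\int|\nabla w|^2\,dx$ for all $w$ in a subspace of $H^1(\R^N)$ of codimension at most $C(N)\int W^{N/2}\,dx$.
\end{itemize}
For $\gamma>0$ let $d(\gamma)$ be the number of indices $i$ with $0<\mu_i<\gamma$. The point of the next lemma is that the coefficient of $\int W^{N/2}$ depends neither on $V$ nor on $\gamma$.

\begin{Lem}\label{LemCount}
Let $0\leq W\in L^{N/2}$ and $0<\gamma\leq A$. If $Z$ is a subspace of $X^+$ on which $Q(w)\leq\int Ww^2\,dx$, then
$$\dim Z\leq d(\gamma)+C_2\int W^{N/2}\,dx+\frac{C_2A^{N/2}}{\gamma}\int_{\{W>\gamma/4\}}W\,dx.$$
\end{Lem}

\begin{proof}
Let $X_0$ be the span of the $e_i$ with $\gamma\leq\mu_i\leq2A$, and let $X_1$ be the closed span of those with $\mu_i>2A$. Then $X_0\oplus X_1$ has codimension $d(\gamma)$ in $X^+$. In this proof $C$ depends only on $N$.

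There is a linear map $T:X\to H^1(\R^N)$ such that $|\nabla Tw|_2^2\leq C\|w\|^2$, and $Tw=w$ on $\Omega$ in case (a) and on $[0,n]^N$ in case (b). Indeed, in case (a) we extend by zero. In case (b) we multiply by a cut-off function with bounded gradient, supported in $[-1,n+1]^N$. Apply (CLR) to $8CW$, extended by zero. It follows that $8\int Ww^2\,dx\leq\|w\|^2$ on a subspace of $X$ of codimension at most $C_2\int W^{N/2}\,dx$. By \eqref{norm}, $\|w\|^2\leq2Q(w)$ on $X_1$. Hence there is a subspace $X_1'\subset X_1$, whose codimension obeys the same bound, such that
\begin{equation}\label{high}
2\int Ww^2\,dx<Q(w)\quad\hbox{for }w\in X_1'\setminus\{0\}.
\end{equation}

The heat kernel of $L$ at time $t$ is at most $e^{tA}$ times the heat kernel of $-\Delta$ on $\R^N$ or on $\mathbb T_n$, respectively. For $t\leq1$ the latter is at most $Ct^{-N/2}$. Taking $t=1/A$ we obtain
$$\sum_{\mu_i\leq2A}e_i(x)^2\leq e^2\sum_ie^{-\mu_i/A}e_i(x)^2\leq CA^{N/2}\quad\hbox{a.e.}$$
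Put $W'=W\mathbf 1_{\{W>\gamma/4\}}$. The nonnegative form $\int W'w^2\,dx$ on $(X_0,|\cdot|_2)$ has trace at most $CA^{N/2}\int W'\,dx$. So it has at most $4C\gamma^{-1}A^{N/2}\int W'\,dx$ eigenvalues that are $\geq\gamma/4$. Let $X_0'$ be spanned by the remaining eigenvectors. Since $W\leq W'+\gamma/4$,
\begin{equation}\label{low}
2\int Ww^2\,dx<\gamma|w|_2^2\leq Q(w)\quad\hbox{for }w\in X_0'\setminus\{0\}.
\end{equation}

If $0\neq w=w_0+w_1\in X_0'\oplus X_1'$, then \eqref{high} and \eqref{low} give
$$\int Ww^2\,dx\leq2\int Ww_0^2\,dx+2\int Ww_1^2\,dx<Q(w_0)+Q(w_1)=Q(w).$$
Thus $Z\cap(X_0'\oplus X_1')=\{0\}$, and the lemma follows for a suitable $C_2$.
\end{proof}

We now fix $\theta=\theta(N,\kappa)\in(0,1)$ so small that
\begin{equation}\label{theta}
C_2(p-1)^{N/2}\kappa^{N/2-1}C_1\,\theta^{N/2-1}\leq\frac{c_1}{2},
\end{equation}
which is possible because $N>2$. We put $R_0=4\sqrt N/\theta$.

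\begin{Lem}\label{LemApprox}
Assume ($\Gamma$), (V1) and (V2). Let $4\sqrt N\leq s\leq\theta R$, and let $H\subset X$ be a finite-dimensional subspace containing $Y\oplus\tX$. Then there is a critical point $u$ of $\J|_H$ such that
\begin{equation}\label{upper}
Q(u)=\int\Gamma|u|^p\,dx\leq C_1(Rs)^{N/2},
\end{equation}
and such that $W=(p-1)\Gamma|u|^{p-2}$ satisfies
\begin{equation}\label{lower}
\frac{c_1}{2}R^{N-1}s\leq d(\gamma)+\frac{C_2A^{N/2}}{\gamma}\int_{\{W>\gamma/4\}}W\,dx\quad\hbox{for all }\gamma\in(0,A].
\end{equation}
\end{Lem}

\begin{proof}
We have $H=(H\cap X^+)\oplus\tX$, and $\J|_H$ is of class $C^2$ and satisfies (A1) and (A2). Moreover $Y\cap\tX=\{0\}$, because $Q$ is positive definite on $Y$. Let $u$ and $Z$ be given by Theorem \ref{ThAbs}. From $\J'(u)(u)=0$ we get $Q(u)=\int\Gamma|u|^p\,dx=N\J(u)$, so \eqref{upper} follows from Lemma \ref{LemY}.

The inequality $\J''(u)\leq0$ on $Z$ means that $Q(w)\leq\int Ww^2\,dx$ there. Since $(p-2)N/2=p$, \eqref{upper} and \eqref{theta} yield
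$$C_2\int W^{N/2}\,dx\leq C_2(p-1)^{N/2}\kappa^{N/2-1}C_1\Big(\frac sR\Big)^{N/2-1}R^{N-1}s\leq\frac{c_1}{2}R^{N-1}s.$$
As $\dim Z\geq c_1R^{N-1}s$, Lemma \ref{LemCount} gives \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
Let $R\geq R_0$ and take any $s$ with $4\sqrt N\leq s\leq\theta R$.

{\em Case (a).} Choose an increasing sequence of finite-dimensional spaces $H_n\supset Y\oplus\tX$ whose union is dense in $X$. Let $u_n\in H_n$ be given by Lemma \ref{LemApprox}. By \eqref{upper}, \eqref{norm} and $|\Omega|<\infty$, the sequence $(u_n)$ is bounded in $X$. Along a subsequence, $u_n\weakto u$ in $X$ and $u_n\to u$ a.e. Then $|u_n|^{p-2}u_n\weakto|u|^{p-2}u$ in $L^{p/(p-1)}$. Hence $\J'(u)$ vanishes on every $H_n$, and $u$ solves \eqref{eq}. By Vitali's theorem $|u_n|^{p-2}\to|u|^{p-2}$ in $L^1$. Passing to the limit in \eqref{upper} and \eqref{lower}, we obtain
\begin{equation}\label{limit}
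\int\Gamma|u|^p\,dx\leq C_1(Rs)^{N/2},\qquad
\frac{c_1}{2}R^{N-1}s\leq d(\gamma)+\frac{C_2(p-1)A^{N/2}}{\gamma}\int\Gamma|u|^{p-2}\,dx
\end{equation}
for all $\gamma\in(0,A]$. Since $d(\gamma)=0$ for small $\gamma$, we conclude that $u\neq0$.

{\em Case (b).} Let $(\varphi_i)\subset C_0^\infty(\R^N)$ be dense in $H^1(\R^N)$. Let $H_n\subset H^1(\mathbb T_n)$ be spanned by $Y\oplus\tX$ and the $n\Z^N$-periodizations of $\varphi_i(\cdot-z)$, where $i\leq n$ and $z\in\Z^N$. This space is finite-dimensional. Let $u_n\in H_n$ and $W_n$ be given by Lemma \ref{LemApprox}. Below, $C$ and $\eta$ denote positive constants independent of $n$.

The spectrum of $L$ on $\mathbb T_n$ is contained in its spectrum on $\R^N$. So there is $\gamma\in(0,1]$ with $|\mu_i|\geq\gamma$ for all $i$ and $n$. In particular $d(\gamma)=0$, and \eqref{norm} gives $\|w\|^2\leq C|Q(w)|$ for $w\in X^+\cup\tX$. Let $w$ be the component of $u_n$ in $X^+$ or in $\tX$. Then $w\in H_n$, and
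$$\|w\|^2\leq C|Q(u_n,w)|=C\Big|\int\Gamma|u_n|^{p-2}u_nw\,dx\Big|\leq C|w|_p\leq C\|w\|$$
by \eqref{upper} and the Sobolev inequality. Hence $\|u_n\|\leq C$.

Since $|W_n|_{N/2}\leq C$, \eqref{lower} and H\"older's inequality show that $\{W_n>\gamma/4\}$ has measure at least $\eta$. Therefore $\int|u_n|^{2+4/N}\,dx\geq\eta$. On each cell $P=z+(0,1)^N$, $z\in\Z^N$, we have
$$\int_P|u_n|^{2+4/N}\,dx\leq C\Big(\int_Pu_n^2\,dx\Big)^{2/N}\|u_n\|^2_{H^1(P)}.$$
Summing over the cells of $\mathbb T_n$, we find $z_n\in\Z^N$ such that $v_n=u_n(\cdot+z_n)$ satisfies $\int_{(0,1)^N}v_n^2\,dx\geq\eta$. Along a subsequence, $v_n\to u$ weakly in $H^1_{loc}(\R^N)$, strongly in $L^2_{loc}(\R^N)$ and a.e. Thus $u\neq0$, and $u\in H^1(\R^N)$ because $\|u_n\|\leq C$. By the choice of $H_n$, for $n\geq i$,
$$\int_{\R^N}\nabla v_n\cdot\nabla\varphi_i+Vv_n\varphi_i-\Gamma|v_n|^{p-2}v_n\varphi_i\,dx=0.$$
Letting $n\to\infty$ we see that $u$ solves \eqref{eq}.
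\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
Here $V=-\lambda$ and $\Gamma=\kappa=1$. The set $\Omega$ contains a cube with side $2\pi\ell$ for every $\ell\leq r/(\pi\sqrt N)$, and (V2) holds on it with $R=\ell\sqrt\lambda$. Put $\Lambda_N=\pi^2NR_0^2$. If $\lambda\geq\Lambda_Nr^{-2}$, we may take $\ell=R_0/\sqrt\lambda$ and $s=4\sqrt N$. By \eqref{limit} we get a solution with
$$0<\J(u)=\frac1N|u|_p^p\leq E_N:=\frac{C_1}{N}\big(4\sqrt NR_0\big)^{N/2}.$$

To count solutions, fix $\ell=r/(\pi\sqrt N)$. Let $t\in(0,\theta]$, and let $\lambda\geq1$ be so large that $s=tR\geq4\sqrt N$. Let $u_t$ be a solution satisfying \eqref{limit} for this $s$, and note that $A=\lambda$ and $R^{N-1}s=t\ell^N\lambda^{N/2}$. Weyl's law holds in every open set of finite measure \cite{FLW}. It gives, for fixed $\delta>0$,
$$d(\delta\lambda)=\#\{k:\lambda<\lambda_k<(1+\delta)\lambda\}=c_\Omega\big((1+\delta)^{N/2}-1+o(1)\big)\lambda^{N/2}\quad\hbox{as }\lambda\to\infty.$$
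So there is $\delta=\delta(t)\in(0,1]$ such that $d(\delta\lambda)\leq\frac14c_1t\ell^N\lambda^{N/2}$ for large $\lambda$. We use the second inequality in \eqref{limit} with $\gamma=\delta\lambda$, and combine the first one with H\"older's inequality. For all large $\lambda$ this gives
$$a(t)\lambda\leq\int_\Omega|u_t|^{p-2}\,dx\leq|\Omega|^{2/p}\Big(\int_\Omega|u_t|^p\,dx\Big)^{2/N}\leq bt\lambda,$$
where $a(t)>0$ is independent of $\lambda$, and $b$ is independent of $t$ and $\lambda$. Choose $\theta=t_1>t_2>\dots>0$ with $bt_{i+1}<a(t_i)$. For each $m$ and all sufficiently large $\lambda$, the solutions $u_{t_1},\dots,u_{t_m}$ have different values of $\int_\Omega|u|^{p-2}\,dx$. Hence they are distinct.
\end{proof}

\begin{Rem}
(a) Let $V=\lambda V_0$, where $V_0$ is continuous and $V_0(x_0)=-b<0$. Take $R=R_0$ and $\ell=R_0/\sqrt{\lambda b}$, and centre $D$ at $x_0$. Then $|\ell^2V+R^2|=R_0^2|V_0+b|/b\leq R_0$ on $D$ for large $\lambda$. This proves the statement made after Theorem \ref{Th2}.

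(b) Conditions (V1)(b) and (V2) are compatible for every large $R$. Let $2\pi\ell<1$ and $D=(0,2\pi\ell)^N$, and choose $\beta$ with $|\ell^2\beta-R^2|\leq R$ which is not a Dirichlet eigenvalue of $D$. Put $V=-\beta$ on $D+\Z^N$ and $V=M$ elsewhere. Then $0\notin\sigma(-\Delta+V)$ for large $M$. Otherwise there would be Bloch waves with eigenvalue $0$, normalized on a cell, for a sequence $M\to\infty$. They would be bounded in $H^1$ of the cell, and a subsequence would converge to a Dirichlet eigenfunction of $D$ with eigenvalue $\beta$.
\end{Rem}

\section{The curl-curl problem}\label{sect:Curl}

In this section $\Omega$ is as in Theorem \ref{Th3} and $\lambda\geq1$. Let $H_0(\mathrm{curl})$ be the closure of $C_0^\infty(\Omega,\R^3)$ in the norm $(|u|_2^2+|\curl u|_2^2)^{1/2}$. A weak solution of \eqref{curl} is a critical point of
$$\J(u)=\frac12Q(u)-\frac16\int_\Omega|u|^6\,dx,\qquad Q(u)=|\curl u|_2^2-\lambda|u|_2^2,$$
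on $X=H_0(\mathrm{curl})\cap L^6(\Omega,\R^3)$.

Let $\cV$ be the $L^2$-orthogonal complement in $H_0(\mathrm{curl})$ of the kernel of the curl. Its elements are divergence free. By \cite[Theorems 2.12 and 2.17]{ABDG}, $\cV\subset H^1(\Omega,\R^3)$ and
\begin{equation}\label{Gaffney}
\|v\|_{H^1}^2\leq C_\Omega\big(|\curl v|_2^2+|v|_2^2\big)\quad\hbox{for }v\in\cV.
\end{equation}
Consequently $X=\cV\oplus\cW$, where $\cW=\{w\in X:\curl w=0\}$ is a closed subspace of $L^6$. The space $\cV$ has a basis of eigenfields of $\curl\curl$, with eigenvalues tending to infinity. Write $\cV=X^+\oplus\widetilde\cV$, where $\widetilde\cV$ corresponds to the eigenvalues $\leq\lambda$. Then $Q\leq0$ on $\widetilde\cV\oplus\cW$.

Put $f(u)=\lambda u+|u|^4u$. There is $c>0$ such that
\begin{equation}\label{mono}
(f(a)-f(b))\cdot(a-b)\geq c|a-b|^6\quad\hbox{for }a,b\in\R^3.
\end{equation}
The next lemma is in the spirit of the concentration-compactness result of \cite{MS}.

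\begin{Lem}\label{LemAE}
Suppose that $u_n\weakto u$ in $X$ and $\int_\Omega f(u_n)\cdot z\,dx=0$ for all $z\in\cW$. Then, along a subsequence, $u_n\to u$ a.e.
\end{Lem}

\begin{proof}
Write $u_n-u=v_n+w_n\in\cV\oplus\cW$. Then $v_n\weakto0$ in $H^1$ and $w_n\weakto0$ in $L^6$. By \cite[Lemma I.1]{Lions}, along a subsequence $|v_n|^6\,dx$ converges weakly in $\Omega$ to a finite, purely atomic measure $\rho$.

Let $B$ be a ball with $\overline B\subset\Omega$. On $B$ we have $w_n=\nabla h_n$ with $\int_Bh_n\,dx=0$, and $h_n\to0$ in $L^6(B)$. Take $\psi\in C_0^\infty(B)$ with $0\leq\psi\leq1$. Since $\nabla(\psi h_n)\in\cW$,
$$\int\psi f(u_n)\cdot w_n\,dx=-\int h_nf(u_n)\cdot\nabla\psi\,dx\to0.$$
Together with \eqref{mono} and H\"older's inequality this gives
$$c\limsup_{n\to\infty}\int\psi|u_n-u|^6\,dx\leq\limsup_{n\to\infty}\int\psi f(u_n)\cdot v_n\,dx\leq C\Big(\int\psi\,d\rho\Big)^{1/6},$$
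with $C$ independent of $\psi$. Given $\eps>0$, we can choose $\psi$ so that $\int\psi\,d\rho<\eps$ and $|\{x\in B:\psi(x)<1\}|<\eps$, by letting it vanish near finitely many atoms. Hence $u_n\to u$ in measure on $B$. As $B$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th3}]
Fix a cube $D$ with side $2\pi\ell$ and $\overline D\subset\Omega$. Put $R=\ell\sqrt\lambda$ and $s=4\sqrt3$, and assume that $R\geq s$. Constants denoted by $C$ depend only on $\Omega$ and $D$.

{\em Step 1. The test space.} Let $Y$ consist of the fields $\Phi=(\partial_2\phi,-\partial_1\phi,0)$, where $\phi$ runs over the space constructed in Lemma \ref{LemY}. The map $\phi\mapsto\Phi$ is injective, since $\phi$ has compact support. Hence $\dim Y\geq c_1R^2s$.

Each $\Phi$ is of class $C^2$ and is the curl of a compactly supported field. Thus $\Phi\in\cV$ and $\curl(\curl\Phi)=-\Delta\Phi$. On $D$ the components of $\Phi$ have their frequencies in the same shell as those of $\phi$. So the proof of Lemma \ref{LemY} applies with $L=-\Delta-\lambda$. It shows that $Q$ is positive definite on $Y$ and that $\J\leq CR^{3/2}$ on $Y\oplus\widetilde\cV\oplus\cW$.

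{\em Step 2. Approximate solutions.} Take increasing sequences of finite-dimensional spaces $\cV_n\subset\cV$ and $\cW_m\subset\cW$ with dense unions, such that $\cV_n\supset Y\oplus\widetilde\cV$. Fix $n$, and apply Theorem \ref{ThAbs} in $\cV_n\oplus\cW_m$ with $\tX=\widetilde\cV\oplus\cW_m$. We obtain a critical point $u^m=v^m+w^m$ of the restricted functional with $|u^m|_6^6\leq CR^{3/2}$. We also obtain a subspace $Z^m\subset\cV_n\cap X^+$ of dimension $\dim Y$ on which $Q(z)\leq5\int|u^m|^4|z|^2\,dx$.

Since $|v^m|_2\leq|u^m|_2$, we may assume that, as $m\to\infty$, $v^m\to v$ in $\cV_n$, $w^m\weakto w$ in $L^6$, and $Z^m\to Z_n$ in the Grassmannian of $\cV_n\cap X^+$. Put $u_n=v+w$. We have $\int f(u^m)\cdot z\,dx=0$ for $z\in\cW_m$, and $f(u^m)$ is bounded in $L^{6/5}$. By density, $\int f(u^m)\cdot(w^m-w)\,dx\to0$. Hence \eqref{mono} implies that $u^m\to u_n$ in $L^6$. Therefore $\J'(u_n)=0$ on $\cV_n\oplus\cW$, and $W_n=5|u_n|^4$ satisfies
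\begin{equation}\label{Zn}
\int_\Omega W_n^{3/2}\,dx\leq CR^{3/2},\qquad Q(z)\leq\int_\Omega W_n|z|^2\,dx\ \hbox{ on }Z_n,\qquad\dim Z_n\geq c_1R^2s.
\end{equation}

{\em Step 3. Passage to the limit.} From $Q(u_n)=|u_n|_6^6$ we see that $(u_n)$ is bounded in $X$. By Lemma \ref{LemAE} we may assume that $u_n\weakto u$ in $X$ and $u_n\to u$ a.e. Then $f(u_n)\weakto f(u)$ in $L^{6/5}$, and so $\J'(u)=0$.

Suppose that $u=0$. Then $W_n\weakto0$ in $L^{3/2}$. Write $X^+=X_0\oplus X_1$, where $X_0$ corresponds to the eigenvalues in $(\lambda,3\lambda]$ and $X_1$ to the larger ones. The space $X_0$ is finite-dimensional and contained in $L^6$. Hence, for large $n$,
$$2\int W_n|z|^2\,dx<Q(z)\quad\hbox{for }z\in X_0\setminus\{0\}.$$
On $X_1$ we have $Q(z)\geq2\lambda|z|_2^2$, so \eqref{Gaffney} gives $\|z\|_{H^1}^2\leq2C_\Omega Q(z)$. Now use an extension operator $H^1(\Omega)\to H^1(\R^3)$ and apply (CLR) to each component. This gives a subspace $X_1'\subset X_1$ of codimension at most $C\int W_n^{3/2}\,dx$ such that
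$$2\int W_n|z|^2\,dx<Q(z)\quad\hbox{for }z\in X_1'\setminus\{0\}.$$
As in the proof of Lemma \ref{LemCount}, $Z_n\cap(X_0\oplus X_1')=\{0\}$. By \eqref{Zn} this forces $c_1R^2s\leq CR^{3/2}$, which is false for large $R$. Hence $u\neq0$ for all sufficiently large $\lambda$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABDG} C. Amrouche, C. Bernardi, M. Dauge, V. Girault: {\em Vector potentials in three-dimensional non-smooth domains}, Math. Methods Appl. Sci. 21 (1998), 823--864.

\bibitem{BL} A. Bahri, P.-L. Lions: {\em Morse index of some min-max critical points. I. Application to multiplicity results}, Comm. Pure Appl. Math. 41 (1988), 1027--1037.

\bibitem{BN} H. Brezis, L. Nirenberg: {\em Positive solutions of nonlinear elliptic equations involving critical Sobolev exponents}, Comm. Pure Appl. Math. 36 (1983), 437--477.

\bibitem{CFP} A. Capozzi, D. Fortunato, G. Palmieri: {\em An existence result for nonlinear elliptic problems involving critical Sobolev exponent}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985), 463--470.

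\bibitem{CFS} G. Cerami, D. Fortunato, M. Struwe: {\em Bifurcation and multiplicity results for nonlinear elliptic problems involving critical Sobolev exponents}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984), 341--350.

\bibitem{CS} J. Chabrowski, A. Szulkin: {\em On a semilinear Schr\"odinger equation with critical Sobolev exponent}, Proc. Amer. Math. Soc. 130 (2002), 85--93.

\bibitem{CP} H. Cheikh Ali, B. Premoselli: {\em Least-energy solutions of the Br\'ezis-Nirenberg problem in the non-coercive case in dimension 3}, preprint (2025).

\bibitem{CSZ} Z. Chen, N. Shioji, W. Zou: {\em Ground state and multiple solutions for a critical exponent problem}, NoDEA Nonlinear Differential Equations Appl. 19 (2012), 253--277.

\bibitem{CW} M. Clapp, T. Weth: {\em Multiple solutions for the Brezis-Nirenberg problem}, Adv. Differential Equations 10 (2005), 463--480.

\bibitem{Comte} M. Comte: {\em Solutions of elliptic equations with critical Sobolev exponent in dimension three}, Nonlinear Anal. 17 (1991), 445--455.

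\bibitem{DS} G. Devillanova, S. Solimini: {\em Concentration estimates and multiple solutions to elliptic problems at critical growth}, Adv. Differential Equations 7 (2002), 1257--1280.

\bibitem{Druet} O. Druet: {\em Elliptic equations with critical Sobolev exponents in dimension 3}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 19 (2002), 125--142.

\bibitem{FLW} R. L. Frank, A. Laptev, T. Weidl: {\em Schr\"odinger Operators: Eigenvalues and Lieb-Thirring Inequalities}, Cambridge University Press, 2023.

\bibitem{GW} D. Galant, T. Weth: {\em Normalized solutions of Nehari-Pankov type to mass-supercritical indefinite variational problems}, arXiv:2601.10941.

\bibitem{GR} F. Gazzola, B. Ruf: {\em Lower-order perturbations of critical growth nonlinearities in semilinear elliptic equations}, Adv. Differential Equations 2 (1997), 555--572.

\bibitem{Lions} P.-L. Lions: {\em The concentration-compactness principle in the calculus of variations. The limit case, Part 1}, Rev. Mat. Iberoamericana 1 (1985), no. 1, 145--201.

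\bibitem{Mederski} J. Mederski: {\em Ground states of a system of nonlinear Schr\"odinger equations with periodic potentials}, Comm. Partial Differential Equations 41 (2016), 1426--1440.

\bibitem{MS} J. Mederski, A. Szulkin: {\em A Sobolev-type inequality for the curl operator and ground states for the curl-curl equation with critical Sobolev exponent}, Arch. Ration. Mech. Anal. 241 (2021), 1815--1842.

\bibitem{Milnor} J. Milnor: {\em Morse Theory}, Princeton University Press, 1963.

\bibitem{PS} L. P\"aiv\"arinta, J. Sylvester: {\em Transmission eigenvalues}, SIAM J. Math. Anal. 40 (2008), 738--753.

\bibitem{Pankov} A. Pankov: {\em Periodic nonlinear Schr\"odinger equation with application to photonic crystals}, Milan J. Math. 73 (2005), 259--287.

\bibitem{SWY} L. Sun, J. Wei, W. Yang: {\em On Brezis' first open problem: a complete solution}, preprint (2025).

\bibitem{SWW} A. Szulkin, T. Weth, M. Willem: {\em Ground state solutions for a semilinear problem with critical exponent}, Differential Integral Equations 22 (2009), 913--926.

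\bibitem{Tanaka} K. Tanaka: {\em Morse indices at critical points related to the symmetric mountain pass theorem and applications}, Comm. Partial Differential Equations 14 (1989), 99--128.

\end{thebibliography}

\end{document}
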